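\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}\newcommand{\EE}{\mathbb E}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\calA}{\mathcal A}\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}\newcommand{\calG}{\mathcal G}
\newcommand{\calL}{\mathcal L}\newcommand{\calN}{\mathcal N}
\newcommand{\calR}{\mathcal R}\newcommand{\calU}{\mathcal U}
\newcommand{\OO}{\mathcal O}\newcommand{\fS}{\mathfrak S}
\def\Sel{\operatorname{Sel}}\def\Gal{\operatorname{Gal}}
\def\ord{\operatorname{ord}}\def\Br{\operatorname{Br}}
\def\rank{\operatorname{rank}}\def\nrd{\operatorname{nrd}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Elliptic curves over the rationals of rank exactly $8$}
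\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that infinitely many $j$-invariants belong to elliptic curves over $\QQ$ of rank exactly $8$. The curves are fibers of an elliptic K3 surface that comes from a Shimura curve, and their rank is found by descent via a $2$-isogeny. The descent rests on a theorem that controls the simultaneous factorization of any number of binary linear forms and two binary quadratic forms.
\end{abstract}
\maketitle

\section{Introduction}

Which integers are the rank of infinitely many elliptic curves over $\QQ$? The heuristic of \cite{PPVW} predicts that every $r\le 20$ is, and infinitely many curves of rank \emph{at least} $19$ are known \cite{Elk26}. Exact ranks are much harder to obtain. The cases $r=0$ and $r=1$ are classical. Zywina settled $r=2$ in \cite{Zyw25}, and then every $r\leq 4$, over any number field, in \cite{Zyw26}. Over $\QQ(i)$, Savoie \cite{Sav} has reached rank $6$. Our main result is the following.

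\begin{thm}\label{T:main}
The elliptic curves over $\QQ$ of rank exactly $8$ have infinitely many distinct $j$-invariants.
\end{thm}

Our curves lie in a single family. Its properties are stated in terms of two finite groups $\fS$ and $\fS'$, defined in \S\ref{S:descent}, which play the role of Selmer groups over $\QQ(t)$. The word \emph{admissible} is also defined there; its main requirement is that all singular fibers lie over rational points, apart from two conjugate pairs.

\begin{thm}\label{T:surface}
There is an admissible elliptic curve $\calE/\QQ(t)$ of rank $8$ for which $\dim\fS+\dim\fS'\le 10$.
\end{thm}

\begin{thm}\label{T:fibers}
If $\calE/\QQ(t)$ is admissible, then $\rank\calE_t(\QQ)\le\dim\fS+\dim\fS'-2$ for infinitely many $t\in\QQ$.
\end{thm}

\subsection{Aside: remarks on the method}
As in \cite{Zyw25,Zyw26,KP}, we combine descent with results on linear patterns of primes, and we adjust Selmer groups using auxiliary primes, a device found already in \cite{CSS}. The families in \cite{Zyw26} are rational elliptic surfaces with a $2$-torsion section, so their rank is at most $4$. We pass to K3 surfaces. The idea of finding fibrations of high rank through rational points on Shimura curves is due to Elkies \cite{Elk08}, and our lattice is built as an orthogonal complement, in the manner of Kneser and Nishiyama \cite{Nis}. We prove that the surface exists but do not compute its equation.

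The price is that the discriminant has two irreducible quadratic factors. Building on Green and Sawhney \cite{GS}, Achenjang and Woo \cite{AW} obtain simultaneous prime values of linear forms and \emph{one} definite quadratic form. We do not make our two quadratic forms prime. We show instead that, on a suitable set, their factorizations are independent of those of the linear forms. The linear forms can then be factored so as to compensate for whatever the quadratic forms do. Multiplying by small elements of a quadratic order, so as to reduce to Gowers norms, is an idea used in \cite{FH,GS}. We do this for two orders at once, and exploit that the stabilizer of a vector in $\operatorname{GL}_2(\QQ)$ is solvable.

We remain far from the predicted range $r\le20$. Families of rank $9$ with a $2$-torsion point exist \cite{EK}, but we know no admissible one.

\section{Descent via two-isogeny}\label{S:descent}

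A reference for this section is \cite[\S X.4]{Sil}. Over a field $K$ of characteristic $0$, consider the $2$-isogenous elliptic curves
\[
E\colon y^2=x^3+ax^2+bx,\qquad E'\colon y^2=x^3-2ax^2+b'x,\qquad b':=a^2-4b.
\]
The $x$-coordinate induces homomorphisms $\delta$ and $\delta'$ from $E(K)$ and $E'(K)$ to $K^\times/(K^\times)^2$, which send $(0,0)$ to $b$ and $b'$. If $E(K)$ is finitely generated, then
\begin{equation}\label{E:rank}
\rank E(K)=\dim\delta(E(K))+\dim\delta'(E'(K))-2.
\end{equation}
All dimensions are over $\FF_2$. We write the Hilbert symbol $(\,,)_v$ and the Legendre symbol $[x/p]$ additively.

For $K=\QQ$, let $W_v$ and $W'_v$ be the images of $\delta$ and $\delta'$ over $\QQ_v$. They are exact annihilators under $(\,,)_v$ and are locally constant in $(a,b)$. At odd primes of good reduction they consist of the unit classes. The Selmer group $\Sel$ consists of the square classes lying in every $W_v$, and it contains $\delta(E(\QQ))$. Define $\Sel'$ likewise.

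Now let $a,b\in\ZZ[m,n]$ be forms of degrees $2d$ and $4d$ with $bb'\ne0$. They define $\calE$ and $\calE'$ over $\QQ(t)$, where $t=m/n$. A \emph{factor} is a primitive irreducible form $F$ dividing $bb'$, taken with a fixed sign. A form $g$ of even degree is a \emph{square at $F$} if, after an even power of $F$ is removed, its value at a root of $F$ is a nonzero square in the field of that root. We say that $F$ has
\begin{itemize}
\item \emph{type A} if $F\nmid b$ and $F\,\|\,b'$,
\item \emph{type B} if $F\nmid b'$, and either $F\,\|\,b$ or $a$ is a square at $F$,
\item \emph{type C} if $F\,\|\,b$ and $F\,\|\,b'$.
\end{itemize}
The curve $\calE$ is \emph{admissible} if every factor has one of these types, there are linear factors of types A and B, and each of $b$ and $b'$ has only linear factors apart from at most one quadratic factor.

Let $\fS$ be the group of square classes of forms $g$ of even degree such that $g$ is a constant times a product of factors of $b$, and at each factor of $b'$ either $g$ or $bg$ is a square. Exchanging $b$ and $b'$ defines $\fS'$. Because of the linear factors of types A and B,
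\begin{equation}\label{E:constants}
\text{neither $\fS$ nor $\fS'$ contains a nontrivial constant.}
\end{equation}

An \emph{$F$-prime} is a prime $p$ together with a primitive $z\in\ZZ_p^2$ such that $\ord_pF(z)=1$. Outside a finite set of primes, the curve with coefficients $a(z),b(z)$ then satisfies
\begin{equation}\label{E:local}
W_p=1\ \text{(type A)},\qquad W'_p=1\ \text{(type B)},\qquad W_p=\langle b(z)\rangle,\ W_p'=\langle b'(z)\rangle\ \text{(type C)}.
\end{equation}
For types A and B see \cite[\S3.3]{Zyw26}. In type C both groups contain the stated class, so they have order $2$ by duality.

\section{Values of linear forms and two quadratic forms}\label{S:forms}

Fix pairwise nonproportional primitive linear forms $L_1,\dots,L_k\in\ZZ[m,n]$ with $k\ge2$, and nonproportional primitive irreducible quadratic forms $Q_1,Q_2$. We call these \emph{the forms}. Fix also $R_1,R_2\in\{1,Q_1,Q_2\}$. Let $q_0$ be the product of the primes that are at most $2k+8$ or divide a resultant or discriminant of the forms.

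\begin{thm}\label{T:forms}
There is an integer $\nu$ with the following property. Let $\calA_1,\calA_2$ be disjoint sets of $\nu$ primes not dividing $q_0$, and let $q\geq 1$ be divisible by $q_0$ and by these primes. Let $z_0\in\ZZ^2$ be primitive modulo $q$ and not a zero of any of the forms, and let $\Omega\subseteq\RR^2$ be a nonempty open cone. Then there is an integral $z\in\Omega$ with $z\equiv z_0\pmod q$ such that, ignoring the primes dividing $q$:
\begin{enumerate}
\item the product of the values of the forms at $z$ is squarefree;
\item each value has a distinguished prime divisor, and $L_i(z)$ has no other for $i\ge3$;
\item for $i=1,2$, the set $X_i$ of undistinguished primes dividing $L_i(z)R_i(z)$ has $\nu$ elements, and the matrix $([p/\ell])_{p\in X_i,\,\ell\in\calA_i}$ is invertible.
\end{enumerate}
\end{thm}

We take $\nu=\nu_0+j$, where $\nu_0$ and $j$ are large in terms of $k$. Order each $\calA_i$, and call $([x/\ell])_{\ell\in\calA_i}$ the \emph{$i$-th vector} of $x$. The first $\nu_0$ coordinates form the \emph{head} of the vector. Replacing $q$ by a power, we may assume that at each $p\mid q$ the values of the forms at $z_0$ have smaller valuation than $q$. Shrinking $\Omega$, we may assume that it is convex and that, on its closure minus the origin, no form vanishes and the $|L_i|$ are distinct.

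\subsection{Uniformity of the primes}
Let $\Lambda$ be the von Mangoldt function. For large $N$, put $Y=\exp((\log N)^{1/10})$. Let $\Lambda_Y$ be $\prod_{p<Y}(1-1/p)^{-1}$ times the indicator of the integers with no prime factor below $Y$. We use the following theorem of Leng \cite{Leng}, which rests on the inverse theorem of \cite{LSS}; see also \cite{Kai}. For every $s\geq 2$ there is $0<c_s<1/10$ such that
\begin{equation}\label{E:Leng}
\|\Lambda-\Lambda_Y\|_{U^s[N]}\ll\exp(-(\log N)^{c_s}),
\end{equation}
provided that there is no Siegel zero of level $Y$. (The theorem compares $\Lambda$ with its Siegel model, which in that case is $\Lambda_Y$.) By the Landau--Page theorem the proviso holds for arbitrarily large $N$, and we let $N\to\infty$ through such values. Set
\[
s=64k+2,\quad A=\lfloor(\log N)^{c_s/5}\rfloor,\quad D=A^j,\quad H=e^{A^3},\quad Z=e^{A^4},\quad X=N/H^2,
\]
and let $P$ be the product of the primes in $(A,2A]$. Implied constants may depend on everything except $N$, unless we say otherwise. We write $x\lesssim y$ if $x\ll A^Cy$ with $C$ \emph{absolute}.

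\begin{lemma}\label{L:uniform}
Let $\calL$ be the set of squarefree products $p_1\cdots p_r$ of primes in $(Z,Z^2]$, where $r\geq0$ is fixed and each $p_h$ lies in a prescribed unit class modulo $q$. Put
\[
f(x)=\frac1{\log N}\sum_{l\in\calL,\ l\mid x}\Lambda(x/l).
\]
There is a function $0\le f^\flat\ll1$ such that $\|f-f^\flat\|_{U^s[N]}\ll Z^{-1/2^s}$, and $f^\flat(x)\gg1/\log N$ whenever $x$ has no prime factor below $Y$.
\end{lemma}
\begin{proof}
Since $|\calL|\le Z^{2r}$, \eqref{E:Leng} lets us replace $\Lambda$ by $\Lambda_Y$; restricting to the interval $[1,N/l]$ costs only a factor $O(\log N)$. This turns $f$ into $C\varphi\varrho$ with $1/\log N\le C\ll1$. Here $\varphi$ indicates that the part of $x$ composed of primes in $(Z,Z^2]$ lies in $\calL$, and $\varrho$ indicates that no other prime below $Y$ divides $x$. Let $\mu\gg1$ be the density of $\varphi$, and put $f^\flat=C\mu\varrho$.

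Consider the valuations, at the primes $p<Y$, of the $2^s$ vertices of a random cube in $[N]$. By the fundamental lemma of the Kubilius model, their joint law is within $O(e^{-\sqrt{\log N}})$ in total variation of the law given by Haar measure. For Haar measure, distinct primes are independent, and at one prime $p$ the joint law of the vertices is within $O(p^{-2})$ of the product of its marginals. Hence $\|(\varphi-\mu)\varrho\|_{U^s[N]}^{2^s}\ll 1/Z$.
\end{proof}

\subsection{A bipartite graph}
To $Q_i=a_im^2+b_imn+c_in^2$ attach $\Theta_i=\left(\begin{smallmatrix}0&-c_i\\a_i&b_i\end{smallmatrix}\right)$. Then $\ZZ[\Theta_i]$ is a quadratic order, $\det(z,\Theta_iz)=Q_i(z)$, and $Q_i(\alpha z)=\det(\alpha)Q_i(z)$ for $\alpha\in\ZZ[\Theta_i]$.

By Chebotarev's theorem, there are disjoint sets $\mathcal P_{i,h}$, for $i=1,2$ and $1\le h\le j$, each consisting of $\gg A/\log A$ primes in $(A,2A]$, with two properties. Both vectors of each $p\in\mathcal P_{i,h}$ equal the $(\nu_0+h)$-th standard basis vector, and $p=\det\pi_p$ for a chosen $\pi_p\in\ZZ[\Theta_i]$ with entries $O(\sqrt A)$. An \emph{$i$-multiplier} is a product $\pi_{p_1}\cdots\pi_{p_j}$ with $p_h\in\mathcal P_{i,h}$. A nonzero vector of size $A^{O(1)}$ lies in $\alpha\ZZ^2$ for only $O(1)$ multipliers $\alpha$.

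\begin{lemma}\label{L:edges}
There is a set $\mathsf E$ of pairs $e=(\alpha_1,\alpha_2)$, with $\alpha_i$ an $i$-multiplier and $|\mathsf E|\gtrsim D^2$, such that each $e$ has a primitive vector $z_e\in\alpha_1\ZZ^2\cap\alpha_2\ZZ^2$ with these properties: $z_e$ lies in a fixed closed subcone of $\Omega\cup\{0\}$, $|z_e|\asymp DA^5$, $z_e\equiv z_0\pmod q$, and all $L_i(z_e)$ and $Q_i(\alpha_i^{-1}z_e)$ are prime to $P$.
\end{lemma}
\begin{proof}
There are $\gg D^2/(\log A)^{2j}$ pairs, and each gives a lattice of index $\asymp D^2$. Only $O(D^2/A^2)$ of these lattices have a nonzero vector shorter than $D/A$. Every other one has a basis of length $O(DA)$. In that basis, the region $|z|\asymp DA^5$ of the subcone contains a convex set of area $\asymp A^{10}$, inradius $\gg A^4$ and diameter $O(A^6)$. Consider its lattice points congruent to $z_0$. Each $p\mid P$ excludes a proportion $O(1/p)$ of them, for a total of $O(1/\log A)$. Divisibility of $z$ by a prime $p\nmid qP$ excludes a proportion at most $\sum_pp^{-2}+o(1)<1/2$. So some point remains.
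\end{proof}

We regard $e$ as an edge from the \emph{left vertex} $\beta_1=\alpha_1^{-1}z_e$ to the \emph{right vertex} $\beta_2=\alpha_2^{-1}z_e$. There are $\lesssim D$ vertices, each of degree $O(D)$. Moreover,
\begin{equation}\label{E:multiplicity}
\text{any two vertices are joined by $\lesssim1$ edges.}
\end{equation}
Indeed, $z_e$ lies in both lattices $\ZZ[\Theta_i]\beta_i$. Their indices $|Q_i(\beta_i)|$ are $\gg D$ and have bounded gcd, so their intersection has index $\gg D^2$. It therefore has $\lesssim1$ primitive vectors of length $\lesssim D$.

Let $\Gamma$ be the group of rational matrices $\sigma=\left(\begin{smallmatrix}1&x\\0&y\end{smallmatrix}\right)$ with $y\neq 0$. We call $y$ the \emph{slope} of $\sigma$. The group acts on $\QQ$ on the right by $\theta^\sigma=x+y\theta$. For each edge $e$ and vertex $\beta$, choose $g_e,g_\beta\in\operatorname{SL}_2(\ZZ)$ with first columns $z_e,\beta$ and entries $A^{O(1)}$. Then
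\[
c_{e,i}:=g_e^{-1}\alpha_ig_{\beta_i}
\]
is an integral element of $\Gamma$ of slope $\det\alpha_i$. Define sets of integral matrices with $y>0$ by
\[
\Phi=\{\sigma: H<x\le2H,\ P\mid y\mid P^A\},\qquad\Phi^+=\{\sigma:0<x\le3H,\ y\mid P^A\}.
\]
We have $c_{e,i}^{-1}\Phi\subseteq\Phi^+$. Since $P$ has at most $A$ prime factors, $|\Phi^+|\ll|\Phi|$.

Let $\Xi$ be the set of $\xi=(m,n)\in[1,X]^2$ with $\xi\equiv(1,0)\pmod{qP^2}$. We will find our vector among the
\[
z=g_e\sigma\xi,\qquad(e,\sigma,\xi)\in\mathsf E\times\Phi\times\Xi.
\]
Each such $z$ is congruent to $z_e$ modulo $qP^2$, and it lies in $\Omega$ because $x$ is much larger than $y$. Hence $L_i(z)=\kappa_i\tilde L_i(z)$, where $\kappa_i$ is a fixed integer composed of primes dividing $q$, and $\tilde L_i(z)\in[1,N]$ is prime to $qP$. Let $\tilde Q_i$ be the part of $|Q_i(\alpha_i^{-1}z)|$ prime to $q$; it is also prime to $P$.

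\subsection{A sieve estimate}

\begin{lemma}\label{L:sieve}
There are $\eta>0$ and $\nu_0$, depending only on $k$, such that for each $(e,\sigma)$ the following hold for $\gg|\Xi|(\log N)^{-k-4}$ values of $\xi$:
\begin{enumerate}
\item no $\tilde L_i(z)$ has a prime factor below $Y$, and no $\tilde Q_i$ has one below $X^\eta$;
\item each $\tilde Q_i$ is squarefree, and when any one of its prime factors is omitted, the heads of the first vectors of the others are linearly independent, as are the heads of their second vectors.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, the constants in main terms depend only on $k$ and $\eta$. At a prime $p\nmid qP$, condition (1) removes a proportion at most $(k+4)/p$ of the classes of $\xi$. Let $V\gg(\log N)^{-k-4}$ be the product of the surviving proportions. For $\eta$ small, the fundamental lemma of the sieve \cite[Ch.~6]{FI}, at level $X^{1/100}$, gives $\gg V|\Xi|$ values of $\xi$ satisfying (1).

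A given integer is a value of $Q_i$ at $X^{o(1)}$ of our vectors. So those $\xi$ that satisfy (1) and have $\tilde Q_i$ not squarefree number at most $X^{2-\eta+o(1)}$.

Suppose that independence fails. The vectors of $\tilde Q_i$ do not depend on $\xi$, and $\tilde Q_i\le X^{2+o(1)}$. Take a nonempty subproduct with zero head, or its complementary divisor. This gives a divisor $1<d\le X^{1.1}$ of $\tilde Q_i$ whose head has one of two given values. As $d$ has boundedly many prime factors, all at least $X^\eta$, Mertens' theorem in progressions gives $\sum1/d\ll2^{-\nu_0}$ for large $N$.

For each $d$, the vector $\xi$ lies in one of $O(1)$ lattices of index $d$. If such a lattice has second minimum at most $X^{0.9}$, its points in $\Xi$ are equidistributed to moduli up to $X^{1/100}$ that are prime to $dqP$, with relative error $O(X^{-1/20})$. The same sieve then shows that it contributes $\ll V|\Xi|/d$. Any other lattice has $d\gg X^{0.9}$ and a nonzero vector of length $O(X^{0.2})$. There are $O(X^{0.4})$ such lattices, each with $O(X^{1.1})$ points in $[1,X]^2$. Thus (2) fails for $\ll2^{-\nu_0}V|\Xi|$ of the $\xi$ satisfying (1), and we take $\nu_0$ large.
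\end{proof}

The \emph{pattern} of $\tilde Q_i$ is the multiset of residues modulo $q$ of its prime factors. Boundedly many patterns occur in Lemma~\ref{L:sieve}. We fix a pair of them that occurs for a proportion $\gg(\log N)^{-k-4}$ of all triples $(e,\sigma,\xi)$. For $w\in\ZZ^2$, let $\psi_i(w)\in\{0,1\}$ indicate that the part of $|Q_i(w)|$ prime to $q$ is squarefree, has no prime factor below $X^\eta$, and has the $i$-th fixed pattern.

Distinguish one member of each pattern. When $\psi_1(\alpha_1^{-1}z)\psi_2(\alpha_2^{-1}z)=1$, the $i$-th vectors of the undistinguished primes of $R_i(z)$ form a fixed set. It is linearly independent by Lemma~\ref{L:sieve}(2) and the choice of the multipliers. Complete it to a basis of $\FF_2^\nu$, and let $\calL_i$ be a set as in Lemma~\ref{L:uniform} whose prescribed classes have the added vectors. For $i\ge3$ put $\calL_i=\{1\}$. With $f_i,f_i^\flat$ the corresponding functions,
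\begin{equation}\label{E:main term}
\EE_{e,\sigma,\xi}\ \psi_1(\alpha_1^{-1}z)\psi_2(\alpha_2^{-1}z)\prod_if_i^\flat(\tilde L_i(z))\gg(\log N)^{-2k-4},
\end{equation}
where $\EE$ denotes the average. Let $G(z)$ be $\prod_if_i(\tilde L_i(z))-\prod_if_i^\flat(\tilde L_i(z))$, divided by a constant so that $|G|\le1$.

\subsection{Independence of the linear forms}

\begin{lemma}\label{L:independence}
We have $\big|\EE_{e,\sigma,\xi}\ \psi_1(\alpha_1^{-1}z)\psi_2(\alpha_2^{-1}z)G(z)\big|\lesssim D^{-1/160}$.
\end{lemma}
\begin{proof}
\emph{Step 1: paths of length two.} Give each point of $\Gamma$ the mass $1/|\Phi^+|$ and work in the real space $\ell^2(\Gamma)$. A \emph{shift by $c$} is an operator $S$ with $(S\varphi)(c\sigma)=\omega(\sigma)\varphi(\sigma)$ and $|\omega|\le1$. Products and adjoints of shifts are shifts.

Fix $\xi$. For a vertex $\beta$ on side $i$, put $\varphi_\beta(\sigma)=1_{\Phi^+}(\sigma)\psi_i(g_\beta\sigma\xi)$, so that $\|\varphi_\beta\|\le1$. For an edge $e$, define a shift $M_e$ by
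\[
(M_e\varphi)(c_{e,1}^{-1}\sigma)=1_\Phi(\sigma)\,G(g_e\sigma\xi)\,\varphi(c_{e,2}^{-1}\sigma).
\]
Since $\alpha_i^{-1}g_e=g_{\beta_i}c_{e,i}^{-1}$, it suffices to prove that $\Sigma:=\sum_e\langle M_e\varphi_{\beta_2},\varphi_{\beta_1}\rangle$ satisfies $\EE_\xi\Sigma^2\lesssim D^{4-1/80}$.

A \emph{path} is a pair $u=(e,e')$ of edges with the same right vertex. Write $\beta,\beta'$ for its left vertices and $\alpha,\alpha'$ for its $1$-multipliers. The operator $S_u=M_{e'}M_e^*$ is a shift by $c_u=c_{e',1}^{-1}c_{e',2}c_{e,2}^{-1}c_{e,1}$. There are $O(D^3)$ paths, and Cauchy--Schwarz over the right vertices gives
\[
\Sigma^2\lesssim D\sum_u\langle S_u\varphi_\beta,\varphi_{\beta'}\rangle.
\]
Discard the paths for which $\det\alpha$ and $\det\alpha'$ share at least $j/2$ primes, or some $|L_i(z_e)|$ equals some $|L_{i'}(z_{e'})|$. Given $e$, these conditions confine the $2$-multiplier of $e'$ to $O(1)$ sublattices of index at least $D^{1/2}$, or to $O(1)$ lines. So we discard $O(D^{5/2})$ paths.

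Let $\calU$ be the set of remaining paths with given $\beta,\beta'$. The sets with $|\calU|<D^{0.9}$ contain $\lesssim D^{2.9}$ paths in all. It now suffices to show, when $|\calU|\ge D^{0.9}$, that
\begin{equation}\label{E:goal}
\EE_\xi\,\|\EE_{u\in\calU}S_u\varphi\|^{32}\lesssim D^{-2/5},\qquad\varphi:=\varphi_\beta.
\end{equation}

\emph{Step 2: closing up.} For contractions $S_u$ with mean $S$, and $\|\varphi\|\le1$, we have
\begin{align*}
\|S\varphi\|^4=\big(\EE_v\langle S^*S_v\varphi,\varphi\rangle\big)^2&\le\EE_v\|S^*S_v\varphi\|^2\\
&=\EE_{u,u'}\langle\EE_vS_v^*S_{u'}S_u^*S_v\varphi,\varphi\rangle\le\EE_{u,u'}\|\EE_vS_v^*S_{u'}S_u^*S_v\varphi\|.
\end{align*}
For fixed $u,u'$, the operator $T_v:=S_v^*S_{u'}S_u^*S_v$ is a shift by $k_v=c_v^{-1}rc_v$, where $r=c_{u'}c_u^{-1}$. Applying the same inequality to the $T_v$ gives
\[
\|\EE_uS_u\varphi\|^{32}\le\EE_{u,u',v,v'}\|\EE_wT_w^*T_{v'}T_v^*T_w\varphi\|^2.
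\]
All $k_v$ have the slope of $r$. So $r':=k_{v'}k_v^{-1}$ has slope $1$, and $k_w^{-1}r'k_w$ \emph{does not depend on $w$}. The operator on the right is therefore a single shift. Write $\omega_w$ for the weight of $T_w^*T_{v'}T_v^*T_w$. Using $|\varphi|\le1$, the left side of \eqref{E:goal} is at most
\begin{equation}\label{E:cycles}
\EE_{u,u',v,v',w,w'\in\calU}\ \EE_{\sigma\in\Phi^+}\ \EE_\xi\ \omega_w(\sigma)\omega_{w'}(\sigma).
\end{equation}
The product $\omega_w(\sigma)\omega_{w'}(\sigma)$ is either identically zero or a product of $64$ terms $G(g_e\sigma_1\xi)$, with $e$ an edge of one of the six paths and $\sigma_1\in\Phi$.

\emph{Step 3: one term is isolated.} We have
\[
L_i(g_e\sigma_1\xi)=L_i(z_e)\,(m+\theta_{e,i}^{\sigma_1}\,n),
\]
where $\theta_{e,i}$ is a fraction with exact denominator $|L_i(z_e)|$. Consider the first term in $\omega_w(\sigma)$, which comes from the first edge $e$ of $w$. We claim that, outside an event of probability $\lesssim D^{-2/5}$ in the six paths, none of its $k$ linear forms is proportional to a form in another of the $64$ terms.

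Call an event of probability $\lesssim D^{-2/5}$ \emph{rare}. By \eqref{E:multiplicity}, an event is rare if, with the other paths fixed, it confines $\alpha$ or $\alpha'$ of one path to $O(D^{1/2})$ values. This applies to the following three events concerning a path $u$.
\begin{enumerate}
\item[(a)] \emph{Some $|L_i(z_e)|$, with $e$ an edge of $u$, has a given value.} This confines the multiplier to $O(1)$ lines.
\item[(b)] \emph{The element $c_u$ has a given slope.} More than $j/2$ of the primes of $\det\alpha$ must divide the numerator of this slope.
\item[(c)] \emph{We have $\theta^{c_u}=\theta'$, for given rationals $\theta,\theta'$ of height $A^{O(1)}$.} Let $p$ divide $\det\alpha$, but neither $\det\alpha'$ nor the denominator of $\theta$. Then $c_uc_{e,1}^{-1}$ is $p$-integral. Hence $\theta'\equiv x\pmod p$, where $x$ is the upper right entry of $c_{e,1}$. Modulo $p$, the matrix $c_{e,1}$ kills $(-x,1)$, so $\alpha$ kills $g_\beta(-\theta',1)$. Therefore $p$ divides the fixed nonzero rational $Q_1(g_\beta(-\theta',1))$. Again more than $j/2$ of the primes of $\det\alpha$ lie in a set of size $O(1)$.
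\end{enumerate}

All elements of $\Gamma$ in play lie in $\operatorname{GL}_2(\ZZ[1/P])$, so they preserve the prime-to-$P$ part of a denominator. Thus (a) deals with the terms coming from $u,u',v,v',w'$. The discarding in Step~1 deals with the second edge of $w$, and the choice of $\Omega$ deals with two forms $L_i\neq L_{i'}$ at the edge $e$.

It remains to compare the four occurrences of $e$, for one index $i$. Put $\theta=\theta_{e,i}^{c_{e,1}}$. The four forms are proportional to $m+\theta^{c\sigma}n$, with
\[
c=1,\qquad k_w,\qquad r'k_w,\qquad k_w^{-1}r'k_w.
\]
We must show that each of the last three elements rarely fixes $\theta$. By (b), we may assume that $r$ has slope different from $1$, and hence a unique fixed point $\rho$. The fixed point of $k_v$ is $\rho^{c_v}$.

If $k_w$ fixes $\theta$, then $\theta=\rho^{c_w}$, so the denominator of $\rho$ determines $|L_i(z_e)|$. This is rare by (a). If $r'k_w$ or $k_w^{-1}r'k_w$ fixes $\theta$, then the translation $r'$ is determined by $u,u',w$. Then $k_v=r'^{-1}k_{v'}$ and its fixed point $\rho^{c_v}$ are determined by $u,u',v',w$. This is rare by (c), and the claim is proved.

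\emph{Step 4: conclusion.} Outside the rare event, telescope the isolated term $G$ into $k$ products, each containing a factor $f_i-f_i^\flat$. The linear form in this factor is proportional to no other form present, nor to $m$ or $n$, which carry the condition $\xi\in\Xi$. All coefficients are $H^{O(1)}$, so this remains true modulo a prime of size $\asymp N$. The generalized von Neumann inequality, which is $s$ applications of Cauchy--Schwarz, bounds the average over $\xi$ by
\[
O\big(N^2|\Xi|^{-1}\max_i\|f_i-f_i^\flat\|_{U^s[N]}\big)\ll H^{O(1)}Z^{-1/2^s}\ll D^{-1}.
\]
So \eqref{E:cycles} is $\lesssim D^{-2/5}$, which proves \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:forms}]
Take $j$ so large that the bound in Lemma~\ref{L:independence} is $O((\log N)^{-2k-5})$. Then \eqref{E:main term} holds with $f_i$ in place of $f_i^\flat$. The terms in which an argument of $\Lambda$ is a proper prime power, or is at most $Z^2$, contribute $O(N^{-1/3})$. Take $z$ from any other nonzero term.

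Away from $q$, each form has a squarefree value at $z$. A prime $p\nmid q$ dividing two of the values would divide $z$, giving $p^2\mid Q_1(z)$. This proves (1). Statements (2) and (3) hold by the choice of the sets $\calL_i$.
\end{proof}

\section{Proof of Theorem~\ref{T:fibers}}

We will apply Theorem~\ref{T:forms} to the factors of $bb'$, adding arbitrary quadratic forms if there are fewer than two. Let $L_1$ have type B and $L_2$ have type A. Let $R_1$ and $R_2$ be the quadratic factors of $b$ and $b'$, or $1$ if there is none.

\subsection{Auxiliary primes}
Let $S$ be a finite set of places containing $\infty$, the divisors of $q_0$ and of the contents of $b$ and $b'$, and the exceptions to \eqref{E:local}. Define $\fS_0\supseteq\fS$ by imposing only the conditions at factors of type A, and $\fS_0'\supseteq\fS'$ by imposing only those of type B. These groups are finite, as in \eqref{E:constants}. Enlarge $S$ so that, whenever one of their elements or its product with $b$ or $b'$ is a square at $F$, its value at every $F$-prime outside $S$ is a local square.

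If $g\in\fS_0\smallsetminus\fS$, then Chebotarev's theorem and \eqref{E:local} give an $F$-prime $(p,z_p)$ of type C with $g(z_p)\notin W_p$. Add a different such prime to $S$ for each $g$, and do the same for $\fS_0'$. At every other $v\in S$ choose any $z_v$ with $bb'(z_v)\ne0$, primitive if $v$ is finite. Let $W_S$ and $W_S'$ be the products of the resulting local images, and put $(\,,)_S=\sum_{v\in S}(\,,)_v$. Evaluating forms at $(z_v)_{v\in S}$, we have
\[
\calN:=\fS_0\cap W_S\subseteq\fS,\qquad\calN':=\fS'_0\cap W'_S\subseteq\fS'.
\]

Let $\calG\supseteq\fS_0$ be the group of square classes generated by the $S$-units and the factors of $b$. Let $\calR_0$ be the space of pairs $(w,h)$, where $w\in W_S'$ and $h$ is a product of factors of $b'$ modulo squares. It contains $\calN'$, through $ch\mapsto(ch,h)$. We choose three sets of distinct $F$-primes outside $S$.

\emph{First set.} Let $(\ell,z_\ell)$ be an $F$-prime of type B, and let $\lambda$ be $\ell$ times an $S$-unit. These define a functional on $\calR_0$:
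\[
\rho_\lambda(w,h)=(\lambda,wh)_S+[h(z_\ell)/\ell].
\]
The common kernel of these functionals is $\calN'$, even if finitely many $\ell$ are excluded. Indeed, the $S$-units are their own annihilator under $(\,,)_S$. So varying the unit shows that, on the kernel, $wh$ is the image of an $S$-unit $c$. Reciprocity then gives $\rho_\lambda(w,h)=[ch(z_\ell)/\ell]$. By scaling $z_\ell$ and by Chebotarev's theorem, this always vanishes exactly when $ch\in\fS_0'$. Choose $\dim\calR_0/\calN'$ such $\lambda$ whose functionals have common kernel $\calN'$, and let $\calL$ be the group of square classes they generate.

\emph{Second set.} An $F$-prime $(\ell,z_\ell)$ of type A gives the character $x\mapsto[x(z_\ell)/\ell]$ of $\calG\oplus\calL$. The restrictions of these characters to $\calG$ have common kernel $\fS_0$, and they include the trivial character. The restriction to $\calL$ can be prescribed independently, since the generators of $\calL$ involve distinct primes outside $S$. Choose $\dim\calG/\fS_0$ such primes whose characters are trivial on $\calL$ and cut out $\fS_0$ in $\calG$.

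Next choose $w_i\in W_S'$ such that the functionals $(\,\cdot\,,w_i)_S$ form a basis of the dual of $\fS_0/\calN$. For each $i$, add a prime whose character is trivial on $\calG$ and equals $(\,\cdot\,,w_i)_S$ on $\calL$. The second set has $\dim\calG/\calN$ primes in all.

\emph{Third set.} Choose $2\nu$ primes, each congruent to $1$ modulo $8$, modulo the primes in $S$, and modulo all primes chosen earlier. Split them into sets $\calA_1$ and $\calA_2$ of size $\nu$. Make those of $\calA_1$ into $L_2$-primes and those of $\calA_2$ into $L_1$-primes, with $z_\ell$ congruent modulo $\ell$ to a primitive integral zero of the linear form. The other factors have $S$-unit values at this zero. So the characters from $\calA_1$ are trivial on $\calG\oplus\calL$, and $\rho_\ell=0$ for $\ell\in\calA_2$. By quadratic reciprocity, the primes of $\calA_2$ are squares modulo those of $\calA_1$ and of the second set.

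Theorem~\ref{T:forms} now gives a vector $z$, with sets $X_1$ and $X_2$, that is as close as we like to all the chosen $z_p$ and to the ray of $z_\infty$. By shrinking $\Omega$, we obtain infinitely many values of $t=m/n$.

\subsection{Selmer group computations}
Fix such a $z$. Let $\calC$ be the group of square classes generated by the $S$-units and the primes dividing $b(z)$. Each factor has its own distinguished prime, so evaluation at $z$ identifies
\[
\calC=\calG\oplus\calL\oplus\langle\calA_2\rangle\oplus\langle X_1\rangle.
\]
Let $\calR$ be the space of pairs $(w,I)$, where $w\in W'_S$ and $I$ is a set of primes outside $S$ dividing $b'(z)$. Counting these primes gives $\dim\calR=\dim\calR_0+\dim\calG/\calN+2\nu$. Hence
\begin{equation}\label{E:dimensions}
\dim\calR-\dim\calC=\dim\calN'-\dim\calN.
\end{equation}
Pair $\calC$ with $\calR$ by
\[
\langle x,(w,I)\rangle=(x,w)_S+\sum_{p\in I}(x,b'(z))_p.
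\]
By \eqref{E:local}, $\Sel$ lies in the left kernel. Send $x'\in\Sel'$ to the pair formed by its image in $W'_S$ and the set of primes outside $S$ where it has odd valuation. This map is injective. By \eqref{E:local} the pairing with its image is $\sum_v(x,x')_v=0$, so $\Sel'$ embeds in the right kernel.

\begin{lemma}\label{L:kernel}
The left kernel is $\calN$.
\end{lemma}
\begin{proof}
It contains $\calN$ because $\calN\subseteq\fS\cap W_S$. Conversely, let $x=g\lambda x_2x_1$ lie in the left kernel, written according to the above decomposition of $\calC$.

Pairing with the primes of $\calA_1$ gives $x_1=1$, by Theorem~\ref{T:forms}(3). Pairing with the second set gives $g\in\fS_0$ and $(\lambda,w_i)_S=0$ for all $i$. Since $x_2$ is a square at every place of $S$, pairing with $(w_i,\emptyset)$ gives $(g,w_i)_S=0$. So $g\in\calN$, and we may assume that $g=1$.

For $(w,h)\in\calR_0$, let $I$ be the set of primes outside $S$ dividing $h(z)$. By reciprocity, $\langle\lambda x_2,(w,I)\rangle$ is the sum of the functionals $\rho$ attached to the generators occurring in $\lambda x_2$, evaluated at $(w,h)$. Those from $\calA_2$ vanish and those from the first set are independent, so $\lambda=1$. Finally, pairing with the primes of $X_2$ gives $x_2=1$, by Theorem~\ref{T:forms}(3) and quadratic reciprocity.
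\end{proof}

By Lemma~\ref{L:kernel} and \eqref{E:dimensions}, the right kernel has dimension $\dim\calN'$. Therefore $\dim\Sel\le\dim\fS$ and $\dim\Sel'\le\dim\fS'$. Theorem~\ref{T:fibers} follows from \eqref{E:rank}. \qed

\section{Proof of Theorem~\ref{T:surface}}

The notation of the previous two sections is no longer in force. We use the theory of discriminant forms \cite{Nik} and the standard dictionary between elliptic K3 surfaces and lattices \cite{SS}.

\subsection{A lattice}
Let $\Lambda$ be the lattice of $(u;v)\in\ZZ^6\times\big(\ZZ^6\cup(\frac12+\ZZ)^6\big)$ with $\sum u_i\equiv2v_1\pmod2$, with norm $\sum u_i^2+2\sum v_i^2$. It is even of determinant $64$, and
\[
2\Lambda^*=\{(u;v)\in\ZZ^{12}:u_1\equiv\dots\equiv u_6\equiv\textstyle\sum v_i\pmod2\}\subseteq\Lambda.
\]
All norms in $\Lambda^*$ are integers. The vectors of norm $2$ in $\Lambda$ are $(\pm e_i\pm e_j;0)$ and $(0;\pm e_i)$. The vectors of norm $4$ in $2\Lambda^*$ are $(\pm2e_i;0)$ and $(0;\pm e_i\pm e_j)$. Put
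\begin{gather*}
r=(1,-1,0,0,0,0;\,0,0,0,0,0,0),\qquad w=(1,1,1,1,1,1;\,1,1,1,0,0,0)\in2\Lambda^*,\\
h=(1,0,2,1,0,-1;\,\tfrac32,\tfrac12,-\tfrac12,\tfrac12,\tfrac32,\tfrac32).
\end{gather*}
We have $r^2=2$, $w^2=12$, $h^2=22$, $r\cdot w=0$, $r\cdot h=1$ and $w\cdot h=6$. These vectors span a lattice of determinant $444$. It is primitive, since an even lattice of odd rank has even determinant. Let $M$ be its orthogonal complement. Of the short vectors just listed, only $\pm s$ lies in $M$, where $s=(0;e_5-e_6)$.

Pairing with $(r,w,h)$ maps $\Lambda^*$ onto $\ZZ^3$ and $\Lambda$ onto $\ZZ\times2\ZZ\times\ZZ$. It follows that $\det M=64\cdot111$, and that $V:=(\Lambda^*\cap M_\QQ)/M$ is the orthogonal complement of $w/2$ in the quadratic space $\Lambda^*/\Lambda$ over $\FF_2$. Note that $(w/2)^2$ is odd.

Let $N$ be generated by orthogonal vectors $n_1,\dots,n_8$ of norm $2$ and by $\frac12\sum n_i$. Then $N^*/N$ is the space of even subsets $I\subseteq\{1,\dots,8\}$ modulo complements, with quadratic form $|I|/2\bmod2$. It is a sum of three hyperbolic planes. Both $V$ and $\{1,2\}^\perp$ are $5$-dimensional, with radical spanned by a vector on which the quadratic form is $1$, so they are isometric. The class of $s/2$ in $V$ has odd norm and differs from that of $w/2$. We may therefore assume that it corresponds to $\{3,4\}$.

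Glue $N$ and $M$ along this isometry. The result is a positive definite even lattice $W$ of rank $17$ and determinant $444$. A root of $W$ has components of norms $(2,0)$, $(0,2)$ or $(1,1)$. So the roots are
\[
\pm n_i\quad\text{and}\quad\tfrac12(\pm n_3\pm n_4\pm s),
\]
and they form a system $A_1^6\oplus A_3$. The reflection $\tau$ in $n_1-n_2$ preserves $W$.

Since $W$ has odd rank, $W^*/W\cong\ZZ/4\ZZ\times\ZZ/111\ZZ$. The element of order $2$ is $(n_1-n_2)/2$, so $\tau$ acts on this product as $(-1,1)$. The vectors $r$, $w$, $2h-r-w$ are orthogonal, of norms $2$, $12$, $74$. Hence the discriminant form of $W$ is that of $\langle-12\rangle$ at $3$ and that of $\langle-74\rangle$ at $37$. In both cases it is the form of $\langle p\varepsilon\rangle$ with $\varepsilon$ a nonresidue modulo $p$.

\subsection{A Shimura curve}
Let $\OO$ be an Eichler order of level $2$ in the rational quaternion algebra of discriminant $111=3\cdot37$. Let $T$ be the trace zero part of the dual of $\OO$ for the reduced trace form, with $x\cdot x=-444\nrd(x)$. This is an even lattice of signature $(2,1)$ and discriminant $444$. At $2$,
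\begin{equation}\label{E:T2}
T\otimes\ZZ_2=\Big\{\begin{pmatrix}x_1&x_2/2\\x_3&-x_1\end{pmatrix}:x_i\in\ZZ_2\Big\},\qquad x\cdot x=111(4x_1^2+2x_2x_3).
\end{equation}
At $p=3,37$, it is the sum of a unimodular plane and $\langle444\varepsilon\rangle$, with $\varepsilon$ a nonresidue. In both cases $444/p$ is a residue modulo $p$. So the discriminant forms of $T$ and $W$ agree at $3$ and $37$. They also agree at $2$, because a form on $\ZZ/4\ZZ$ is determined by its signature and both lattices have signature $1$ modulo $8$.

Let $U$ be the hyperbolic plane and put $L=U\oplus W(-1)$. Then $L$ and $T$ are orthogonal complements in the K3 lattice $H$. The embedding of $L$ is unique by \cite[Theorem~1.14.4]{Nik}.

Choose a $\tau$-stable chamber in the positive cone of $L$ for which $U$ is spanned by a fiber and a zero section, and $n_1,n_2,n_5,\dots,n_8$ are fiber components. Choose a primitive $\tau$-invariant class $\lambda$ in its interior. The K3 surfaces with a primitive embedding of $L$ in their Picard group making $\lambda$ ample form a Deligne--Mumford stack over $\QQ$ \cite{Dol,Ach}. Let $\mathcal M$ be its quotient by $\tau$, and let $C/\QQ$ be the smooth projective model of the coarse space.

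By the Torelli theorem and surjectivity of the period map, $C(\CC)$ is the quotient of the period domain $\CC\smallsetminus\RR$ of $T$ by the group $\Delta$ of isometries of $T$ that act trivially on the odd part of $T^*/T$. Up to sign, the isometries of $T$ are the conjugations by the normalizer of $\OO$. The group $\OO^\times$ acts trivially on $T^*/T$, and the Atkin--Lehner element $w_p$ acts as $-1$ on the $p$-part alone. Therefore
\[
C_\CC\cong X_0^{111}(2)/\langle w_2,w_{111}\rangle,\qquad X_0^{111}(2):=\OO^\times\backslash(\CC\smallsetminus\RR).
\]

\begin{lemma}\label{L:P1}
The curve $C$ is isomorphic to $\mathbb P^1$ over $\QQ$.
\end{lemma}
\begin{proof}
We use Eichler's formulas as given in \cite{Ogg}. For an imaginary quadratic order $R$ that is maximal at $3$ and $37$, the number of points of $X_0^{111}(2)$ with CM by $R$ is
\[
h(R)\,\big(1+(\tfrac R2)\big)\big(1-(\tfrac R3)\big)\big(1-(\tfrac R{37})\big),
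\]
where $(\frac Rp)$ is the Eichler symbol. There are no elliptic points, so the genus satisfies $2g-2=2\cdot36\cdot3/6=36$. The class numbers of the discriminants $-111$, $-444$ and $-888$ are $8$, $8$ and $12$. Hence $w_{111}$ has $32$ fixed points and $w_{222}$ has $12$, while $w_2$ has none. Since $36=4\cdot(-2)+44$, the curve $C$ has genus $0$.

The discriminant $-148$ has class number $2$ and gives four CM points. They are permuted freely by $\langle w_2,w_{111}\rangle$, so they give a single point of $C(\CC)$. The lattice $444\,T^*$ is the trace zero part of $\ZZ+2\OO$. So this is the only point whose K3 surface has transcendental lattice of rank $2$ and determinant $148$.

Forgetting everything but $\lambda$ defines a map over $\QQ$ to the coarse moduli space of polarized K3 surfaces with rational double points. It extends to all of $C$, because it does so over $\CC$. The rank and determinant of the N\'eron--Severi lattice are unchanged by $\operatorname{Aut}(\CC)$, so our point is rational.
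\end{proof}

\begin{lemma}\label{L:X}
There is a K3 surface $X/\QQ$ with $\operatorname{NS}(X_{\Qbar})=L$ and $\lambda$ ample, such that $\Gal(\Qbar/\QQ)$ has image $\langle\tau\rangle$ in $\operatorname O(L)$ and every Galois invariant class in $H^2(X_{\Qbar},\mu_2)$ lies in $L/2L$.
\end{lemma}
\begin{proof}
Since $-1\notin\Delta$, the generic point of $\mathcal M$ has no automorphisms. So there is a universal family over a dense open subset of $C$. Its geometric monodromy contains an element acting as $\tau$ on $L$. It also contains the image of the norm one group $\OO^1$, which acts trivially on $L$.

By Lemma~\ref{L:P1} and Hilbert's irreducibility theorem, there is a fiber $X/\QQ$ whose Galois image on $H^2(X_{\Qbar},\mu_{10})\cong H/10H$ contains the geometric monodromy. By strong approximation, $\OO^1$ is dense in its $2$-adic and $5$-adic counterparts. In particular it preserves no line of $T/5T$, so $\operatorname{NS}(X_{\Qbar})=L$.

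Suppose that $y\in H$ is invariant modulo $2$, and let $x\in T^*$ be its projection. Then $gxg^{-1}-x\in2T$ for all $g\in\OO^1$. In the coordinates \eqref{E:T2}, $4x_1,x_2,x_3$ lie in $\ZZ_2$. For $g=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $g=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$, the difference is $(x_3,-4x_1-2x_3,0)$ and $(-x_2,0,4x_1-2x_2)$, respectively. So $4x_1,x_2,x_3$ are all even. Thus $x\in2T^*$ and $y\in L+2H$.
\end{proof}

\subsection{The singular fibers}
The plane $U\subseteq L$ gives an elliptic fibration on $X$, with a section, over $\QQ$. Its reducible fibers are six of type $\mathrm I_2$ or $\mathrm{III}$ and one of type $\mathrm I_4$. The fibers containing $n_1$ and $n_2$ are conjugate. The other five are defined over $\QQ$, as are all of their components. In particular the base is $\mathbb P^1_\QQ$. Let $\calE/\QQ(t)$ be the generic fiber.

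The group $\calE(\Qbar(t))$ is the quotient of $W$ by its root lattice, so it has rank $17-9=8$. The intersection numbers of a section with $n_1$ and $n_2$ lie in $\{0,1\}$ and have the same parity, so they are equal. The class of every section is therefore fixed by $\tau$, and the section is defined over $\QQ$. Thus $\calE(\QQ(t))$ has rank $8$.

The vector $\frac12\sum n_i$ gives a section of order $2$ that misses the identity component of each reducible fiber. Placing it at $(0,0)$ gives forms $a,b$ of degrees $4$ and $8$ as in \S\ref{S:descent}. From the list of reducible fibers,
\[
b=F_0^2F_1F_2F_3F_4Q
\]
up to a constant, with the $F_i$ linear and $Q$ an irreducible quadratic form, and $b'$ is squarefree. The form $a$ is a square at $F_0$, because the $\mathrm I_4$ fiber is split. So every factor has type A, B or C, and $F_0$ has type B.

\begin{lemma}\label{L:roots}
At least six roots of $b'$ are rational.
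\end{lemma}
\begin{proof}
Translation by $(0,0)$ is a symplectic involution $\iota$ of $X$. Its eight fixed points are the singular points of the fibers over the roots of $b'$. Every class $x\in M\cap s^\perp$ is orthogonal to the zero section and to all fiber components, so it is fixed by $\iota$. The corresponding line bundle on $X_{\Qbar}$ has two $\iota$-linearizations, which differ by a sign. Let $J(x)$ be the set of fixed points at which $\iota$ acts by $-1$, taken modulo complements.

The map $J$ is additive, and $J(x)$ is Galois invariant because $x$ is. By the holomorphic Lefschetz formula, the trace of $\iota$ on the cohomology of the bundle is $2-|J(x)|/2$. By Riemann--Roch, this is an integer congruent to $x^2/2$ modulo $2$. So $J$ is a map of quadratic spaces over $\FF_2$ into a copy of $N^*/N$.

The following vectors lie in $M\cap s^\perp$:
\begin{align*}
y_1&=(0,0,0,1,-1,0;\,0,0,0,-1,0,0),& y_3&=(-1,-1,0,0,0,0;\,0,1,0,0,0,0),\\
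y_2&=(0,0,0,0,1,-1;\,0,0,0,-1,0,0),& y_4&=(0,0,0,0,1,0;\,\tfrac12,-\tfrac12,-\tfrac12,\tfrac32,-\tfrac12,-\tfrac12).
\end{align*}
Their norms are $4,4,4,8$. The products $y_1\cdot y_2$ and $y_3\cdot y_4$ are odd, and the other products are even. Their images under $J$ thus span two orthogonal hyperbolic planes, which Galois fixes pointwise. The orthogonal complement is a third hyperbolic plane. Its only nontrivial isometry is the reflection in a two-element subset, which is a transposition. Since $S_8$ acts faithfully on $N^*/N$, Galois moves at most two of the eight points.
\end{proof}

The nonzero form $a$ has at most four roots, so some linear factor of $b'$ has type A. Hence $\calE$ is admissible.

\subsection{The groups $\fS$ and $\fS'$}

\begin{lemma}\label{L:S}
We have $\dim\fS\le\dim\delta(\calE(\Qbar(t)))$.
\end{lemma}
\begin{proof}
The form $b$ has six factors. By \eqref{E:constants} and the even degree condition, $\dim\fS\le5$. At a simple root of $b$, the image of a section under $\delta$ has odd valuation exactly when the section misses the identity component. By the construction of $W$, the parities of the products with $n_1,n_5,n_6,n_7,n_8$ take all $2^5$ values. So the image of $\delta$ has dimension at least $5$.
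\end{proof}

\begin{lemma}\label{L:S'}
We have $\dim\fS'\le\dim\delta'(\calE'(\Qbar(t)))$.
\end{lemma}
\begin{proof}
View $g\in\fS'$ as a square class of $\QQ(t)$. Consider the quaternion algebra $(g,x)$ over $\QQ(X)$, where $x$ is the Weierstrass coordinate. We check that it is unramified.

On the generic fiber, the divisor of $x$ is divisible by $2$. Along a smooth fiber, $g$ and $x$ have even valuation. Over a factor of type A the fiber is $y^2=x(x+a/2)^2$, on which $x$ is a nonzero square. Over a factor of $b$, either $g$ or $b'g$ is a square in the completion of $\QQ(t)$. Moreover $(b',x)=0$, since $x$ equals $(x+a/2)^2-b'/4$ up to squares.

So $(g,x)\in\Br(X)[2]$. It lifts to $H^2(X,\mu_2)$, and therefore vanishes in $\Br(X_{\Qbar})$ by Lemma~\ref{L:X}. Under the isomorphism $\Br(\calE_{\Qbar(t)})\cong H^1(\Qbar(t),\calE)$, the class $(g,x)$ is the image of $g\in H^1(\Qbar(t),\langle(0,0)\rangle)$. Its vanishing means that $g\in\delta'(\calE'(\Qbar(t)))$. By \eqref{E:constants}, the resulting map from $\fS'$ is injective.
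\end{proof}

Lemmas~\ref{L:S} and \ref{L:S'}, together with \eqref{E:rank} over $\Qbar(t)$, give $\dim\fS+\dim\fS'\le8+2$. This proves Theorem~\ref{T:surface}. \qed

\section{Proof of Theorem~\ref{T:main}}

Let $\calE$ be the curve of Theorem~\ref{T:surface}. By Theorem~\ref{T:fibers}, $\rank\calE_t(\QQ)\le8$ for infinitely many $t\in\QQ$. The $j$-invariant of $\calE$ is nonconstant, since there is a fiber of type $\mathrm I_4$. Silverman's specialization theorem \cite{Sil83} gives $\rank\calE_t(\QQ)\ge8$ for all but finitely many $t$. So infinitely many fibers have rank exactly $8$, and each $j$-invariant is shared by only finitely many of them. \qed

\end{document}
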